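# Recessive solutions and the Borg–Marchenko theorem for equations of arbitrary even order

Claude

*Autonomous unpublished manuscript*

**Abstract.** A scalar symmetric differential equation of order $2n\ge4$ with a regular endpoint is shown to be determined, up to a Liouville transformation, by the $n\times n$ spectral matrix of one self-adjoint realization. For the Friedrichs extension this means that the initial values of the recessive solutions determine the equation. Only local integrability is required of the lower coefficients, the weight, and the reciprocal of the leading coefficient. This extends the uniqueness theorems of Borg, Marchenko, and Bennewitz to every even order and removes the analyticity assumed by Sakhnovich and Khachatryan.

*2020 Mathematics Subject Classification:* Primary 34A55; Secondary 34B20, 47E05, 39A06.

*Key words and phrases:* Friedrichs extension; recessive solution; spectral matrix; inverse problem; Paley–Wiener theorem.

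## 1. Introduction

The Friedrichs extension of a semibounded difference or differential operator is described by recessive solutions. This was proved by Marletta and Zettl [16] for differential operators of even order, by Došlý and Hasil [8] for banded matrices, and by Zemánek [25] for a class of discrete symplectic systems. In each case the initial value of the recessive solution, viewed as a function of the spectral parameter, gives the Weyl function of the extension and hence its spectral matrix.

We ask whether these data in turn determine the equation. The answer is positive for banded matrices and negative for general discrete symplectic systems, both for elementary reasons, see Remark 3.9. There remains the equation
$$
\ell y:=\frac1w\sum_{j=0}^n(-1)^j\big(p_j\,y^{(j)}\big)^{(j)}=\lambda y\quad\text{on }[0,b),\qquad 0<b\le\infty, \tag{1.1}
$$
where $1/p_n,p_{n-1},\dots,p_0,w$ are real and locally integrable on $[0,b)$, and $p_n,w>0$ almost everywhere. Here the question is the classical inverse problem for the spectral matrix.

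We prove that for every $n\ge2$ the spectral matrix determines (1.1), and the boundary condition at $b$, up to a substitution $y\mapsto h\cdot(y\circ\phi)$. The precise statement is Theorem 3.5. It also covers complex quasi-differential expressions and does not need semiboundedness. In particular:

- If $p_n$ and $w$ are known, the spectral matrix determines $b$ and $p_0,\dots,p_{n-1}$.
- The Weyl function of a beam $(py'')''=\lambda wy$ determines its length, stiffness, and density, with no smoothness assumption.
- A regular equation is determined, up to the substitution above, by $n+1$ spectra, provided that two specified ones are disjoint.

For $n=1$ uniqueness is the theorem of Borg [6] and Marchenko [15]. De Branges [7] proved it for $2\times2$ canonical systems, Bennewitz [3] for locally integrable $1/p_1,p_0,w$, and Eckhardt, Gesztesy, Nichols, and Teschl [9] for distributional potentials. For $n\ge2$ the problem was treated by Sakhnovich [21] and Khachatryan [11] with triangular transformation operators. They assumed analytic coefficients, and without analyticity such operators need not exist, as Matsaev [17] showed.

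The later theory therefore turned to other data. Leibenzon [14] used $2n-1$ boundary value problems, of which only one is self-adjoint. Yurko's Weyl matrix [24] describes a complete flag of solutions, while the spectral matrix describes only its middle member. See also [2] for scattering on the line and [5] for distributional coefficients. Barcilon [1] stated that $n+1$ spectra determine a regular equation with $p_n=w=1$. The only complete proof that we know is for $n=2$, by Guan, Yang, and Bondarenko [10]. To our knowledge, uniqueness from the spectral matrix was open for $n\ge3$ even with $p_n=w=1$ and smooth coefficients, and for $n=2$ with nonsmooth $p_2$ and $w$.

Our plan is the one used for $n=1$ in [3, 7]: we recognize the support of a function from the growth of an entire function. The new difficulty is that the solutions have several exponential rates. One application of the Phragmén–Lindelöf principle compares the fastest rate with the slowest, and so it locates the support only roughly. We remove the rates one at a time, alternating between the positive and negative $\lambda$-axes. Asymptotic formulas for the solutions are not available under our assumptions. We replace them by two-sided estimates for exterior powers of the transition matrix.

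Section 2 contains the setting and the reduction to a statement about unitary equivalence. In Section 3 we prove the support theorem, the main result, and its corollaries.

## 2. Preliminaries

We fix $n\ge2$ and put $N:=2n$. The canonical basis of $\mathbb C^N$ is $e_1,\dots,e_N$. Vectors carry the Euclidean norm $|\cdot|$ and matrices the operator norm. Let $\mathcal J$ be the antidiagonal matrix with $\mathcal J_{j,N+1-j}=(-1)^{n+j}$. With $z\in\mathbb C^N$ we associate $x,u\in\mathbb C^n$ by $x_j:=z_j$ and $u_j:=(-1)^{n+j}z_{N+1-j}$, so that
$$z^*\mathcal J\hat z=x^*\hat u-u^*\hat x .$$

**Hypothesis 2.1.** The $N\times N$ complex matrix function $A$ and the function $w$ are locally integrable on $[0,b)$. Almost everywhere,
$$
A^*\mathcal J+\mathcal JA=0,\qquad A_{ij}=0\ \ (j>i+1),\qquad r_j:=A_{j,j+1}>0\ \ (j<N),\qquad r_N:=w>0 .
$$

The first condition implies $r_j=r_{N-j}$ for $j<N$. We write $\ell y=f$ if $y=z_1$ for a locally absolutely continuous solution of
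$$
z'=Az+(-1)^nwf\,e_N .
$$
The vector $z=z_y$ of quasi-derivatives is determined by $y$. Expression (1.1) is the case in which the only nonzero entries of $A$ are
$$
r_n=1/p_n,\qquad r_j=1\ \ (j\ne n,\ j<N),\qquad A_{N-j,\,j+1}=(-1)^{n-j+1}p_j\ \ (0\le j<n). \tag{2.1}
$$
We put
$$
R:=\operatorname{diag}(r_1,\dots,r_N),\qquad g:=(r_1\cdots r_N)^{1/N},\qquad \tau(t):=\int_0^tg .
$$
The function $g$ is positive and locally integrable. Hence $\tau$ and its inverse are locally absolutely continuous.

Let $\mathcal H:=L^2_w(0,b)$ with $\langle f,\hat f\rangle=\int\bar f\hat fw$, and let $\|\cdot\|_I$ be the norm over a subinterval $I$. Let $T_{\max}$ be the maximal operator of $\ell$ in $\mathcal H$. We use the standard theory of such operators, see [18, 23], in particular the following three facts.

- The Lagrange identity $(z_y^*\mathcal Jz_{\hat y})'=w\,(\overline{\ell y}\,\hat y-\bar y\,\ell\hat y)$ holds.
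- The values of $z_y$ at the two ends of a compact interval $I$ can be prescribed arbitrarily, with $\ell y\in L^2_w(I)$. This is the patching lemma.
- On every nondegenerate compact interval $I\subset[0,b)$,
$$
\max_I|z_y|\le C_I\big(\|y\|_I+\|\ell y\|_I\big). \tag{2.2}
$$

**Hypothesis 2.2.** Hypothesis 2.1 holds, and $T$ is a self-adjoint restriction of $T_{\max}$ such that $x_y(0)=0$ for all $y\in\operatorname{dom}T$.

Let $\mathcal D_0$ consist of the functions in $\operatorname{dom}T_{\max}$ that vanish near $b$. Let $T_+$ be the restriction of $T_{\max}$ to $\operatorname{dom}T+\mathcal D_0$. Thus $T_+$ keeps the boundary condition at $b$ and has none at $0$. It is closed, and the condition $x(0)=0$ restricts it to $T$. The map $\Gamma y:=z_y(0)$ sends $\operatorname{dom}T_+$ onto $\mathbb C^N$. The Lagrange form vanishes at $b$ on $\operatorname{dom}T_+$, so
$$
\langle T_+y,\hat y\rangle-\langle y,T_+\hat y\rangle=-(\Gamma y)^*\mathcal J\,\Gamma\hat y . \tag{2.3}
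$$

For $0\le s<b$, restricting the graph of $T_+$ to $(s,b)$ gives an operator $T_+^s$ in $L^2_w(s,b)$. Since the boundary conditions are separated, the condition $x(s)=0$ makes it self-adjoint. Hence every result below applies also on $[s,b)$.

Choose a row $\chi$ of $n$ functions from $\mathcal D_0$ with $x_\chi(0)=I$. For $\lambda$ in the resolvent set of $T$, the row
$$
\Psi(\lambda):=\chi-(T-\lambda)^{-1}(T_+-\lambda)\chi \tag{2.4}
$$
is the basis of $\ker(T_+-\lambda)$ with $x(0)=I$. The *Weyl function* $M(\lambda)$ is the corresponding value of $u(0)$. It describes the subspace
$$\mathcal L(\lambda):=\Gamma\ker(T_+-\lambda)=\{z\mid u=M(\lambda)x\}.$$
We have
$$
\operatorname{Im}M(\lambda)=(\operatorname{Im}\lambda)\,\Psi(\lambda)^*\Psi(\lambda),\qquad \Psi(\lambda)-\Psi(\mu)=(\lambda-\mu)(T-\mu)^{-1}\Psi(\lambda). \tag{2.5}
$$
So $M$ is a Nevanlinna function. The measure in its integral representation is the *spectral matrix* of $T$. The representation has no linear term, because (2.5) gives $\Psi(is)\to0$ as $s\to\infty$. Therefore the spectral matrix determines $M$ up to an additive Hermitian constant.

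Suppose that the minimal operator of (1.1) is bounded below by $\nu$, and let $T_F$ be its Friedrichs extension. On a compact interval the Friedrichs extension is given by Dirichlet conditions [18]. Hence $\operatorname{dom}T_F$ contains all $y\in\mathcal D_0$ with $x(0)=0$, and the Lagrange identity shows that $T_F$ satisfies Hypothesis 2.2.

For $\lambda<\nu$, the *recessive solution* $(X,U)$ with $X(0)=I$ is the limit as $c\to b$ of the solutions with $X(0)=I$ and $X(c)=0$. This is Reid's construction [20], whose discrete form appears in [25, Lemma 3.2]. The forms of the Dirichlet operators on $(0,c)$ are restrictions of the form of $T_F$ to increasing subspaces whose union is a form core. So their resolvents at $\lambda$ converge strongly to that of $T_F$. By (2.4) and (2.2), the Weyl function of $T_F$ is
$$
M(\lambda)=U(0,\lambda)\,X^{-1}(0,\lambda),\qquad\lambda<\nu . \tag{2.6}
$$

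For $|\lambda|\ge1$ we write
$$\lambda=(-1)^n\omega\rho^N,\qquad \rho\ge1,\quad|\omega|=1 .$$
Let $S_\rho:=\operatorname{diag}(1,\rho^{-1},\dots,\rho^{1-N})$. Let $\Pi$ be the unitary matrix with $\Pi e_{j+1}=e_j$ for $j<N$ and $\Pi e_1=\omega e_N$. If $(\ell-\lambda)y=f$, then $v=S_\rho z_y$ solves
$$
v'=(\rho R\Pi+B_\rho)v+\varphi,\qquad\varphi:=(-1)^n\rho^{1-N}wf\,e_N, \tag{2.7}
$$
where $\|B_\rho\|\le\sum_{i,j}|A_{ij}|$.

The *type* of an entire function $F$ with values in a Hilbert space will mean
$$
\limsup_{|\lambda|\to\infty}|\lambda|^{-1/N}\log^+\|F(\lambda)\| . \tag{2.8}
$$
By (2.7) and Gronwall's inequality, the solution of an initial value problem with $\lambda$-independent data has finite type on each compact interval.

**Lemma 2.3.** *Let $F$ be an entire function of finite type.*

1. *If $F$ tends to zero along a ray, then $F\equiv0$.*
2. *If the upper limit (2.8) taken along one ray is at most $\kappa$, then the type of $F$ is at most $\kappa/\cos(\pi/N)$.*

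*Proof.* We may assume that the ray is the negative half-axis. Since $1/N<1/2$, the Phragmén–Lindelöf principle applies in the plane cut along this ray. In the first case it shows that $F$ is bounded, hence constant, hence zero. In the second case apply it to $F(\lambda)\exp(-\kappa'\lambda^{1/N})$ with $\kappa'>\kappa/\cos(\pi/N)$. This function is bounded on both sides of the cut, and therefore everywhere. ∎

Objects belonging to a second equation of the same order carry a tilde. We consider the condition
$$
\tilde{\mathcal L}(\lambda)=K\mathcal L(\lambda)\ \text{ for all }\lambda\notin\mathbb R,\qquad\text{where $K$ is constant and }K^*\mathcal JK=\mathcal J . \tag{2.9}
$$
It holds when the spectral matrices coincide, with $K:(x,u)\mapsto(x,u+(\tilde M-M)x)$. The next lemma is a version of the known fact that a Weyl function determines a simple symmetric operator, see [13]. Operator identities include equality of domains.

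**Lemma 2.4.** *Let both equations satisfy Hypothesis 2.2. If (2.9) holds, then there is a unitary $\mathcal U:\mathcal H\to\tilde{\mathcal H}$ with*
$$
\mathcal UT_+=\tilde T_+\mathcal U,\qquad\tilde\Gamma\mathcal U=K\Gamma . \tag{2.10}
$$
*Conversely, every unitary operator satisfying the first identity satisfies the second one with some $K$ as in (2.9).*

*Proof.* Let $\mathcal N$ be the span of the spaces $\ker(T_+-\lambda)$ with $\lambda\notin\mathbb R$. If $f\perp\mathcal N$, then (2.3) shows that $y(\lambda)=(T-\lambda)^{-1}f$ has $\Gamma y(\lambda)=0$. Its restriction to any $(0,c)$ with $c<b$ thus extends to an entire function of finite type. This function tends to zero along the imaginary axis, so it vanishes by Lemma 2.3. Hence $f=0$, and $\mathcal N$ is dense.

By (2.5), $(T-i)^{-1}$ maps a dense subspace of $\mathcal H$ into $\mathcal N$. Since $\operatorname{dom}T_+=\operatorname{dom}T+\ker(T_+-i)$, it follows that $\mathcal N$ is a core of $T_+$.

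For $\psi\in\ker(T_+-\lambda)$, let $\mathcal U\psi$ be the element of $\ker(\tilde T_+-\lambda)$ with initial vector $K\Gamma\psi$. By (2.3), this preserves inner products between the kernels at $\lambda$ and $\mu$ when $\mu\ne\bar\lambda$. By continuity it does so also when $\mu=\bar\lambda$. Thus $\mathcal U$ extends to a unitary operator mapping $\mathcal N$ onto $\tilde{\mathcal N}$. The identities (2.10) hold on these cores and extend by closure and (2.2).

For the converse, $\ker\Gamma$ is the null space of the form (2.3), and $\mathcal U$ preserves this form. So $\mathcal U$ induces a matrix $K$ with the required properties. ∎

## 3. Main result

Hypothesis 2.2 is assumed throughout this section. By an *entire family for* $f\in\mathcal H$ we mean an entire function $y:\mathbb C\to\mathcal H$ such that
$$
y(\lambda)\in\operatorname{dom}T_+,\qquad(T_+-\lambda)\,y(\lambda)=f\qquad\text{for all }\lambda\in\mathbb C .
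$$
We denote by $\theta(s)$ the type of its restriction to $(s,b)$.

Three lemmas lead to the support theorem. The first locates the support of $f$ roughly when the type is small. The second gives the growth of exterior powers of the transition matrix, and the third uses it to separate fast solutions from slow ones.

**Lemma 3.1.** *For $0\le s<c<b$ there is $\delta(s,c)>0$ with the following property. If an entire family $y$ for $f$ has $\theta(s)<\delta(s,c)$, then $f$ and all $y(\lambda)$ vanish on $(c,b)$.*

*Proof.* By passing to $T_+^s$ we may assume $s=0$. Let $\lambda=i\rho^N$. We first find $\delta>0$ such that, for all large $\rho$,
$$
\|\psi\|_{(c,b)}\le e^{-\delta\rho}\|\psi\|\qquad\text{for all }\psi\in\ker(T_+-\lambda). \tag{3.1}
$$
Put $H:=-i\mathcal J$, $v:=S_\rho z_\psi$, and $m(t):=\|\psi\|^2_{(t,b)}$. The Lagrange identity gives
$$2\rho\,m(t)=v^*(t)Hv(t)\le|v(t)|^2 .$$

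Choose a matrix $R_0$ with positive diagonal in the essential range of $R$ on $(0,c)$, and put $W_0:=\exp(R_0\Pi)$. The system $v'=R_0\Pi v$ represents an equation $\ell_0y=iy$ with constant coefficients satisfying Hypothesis 2.1. Its Lagrange identity on $[0,1]$ shows that $H-W_0^*HW_0\ge2\gamma I$ for some $\gamma\in(0,1)$.

By Gronwall's inequality there is $\kappa>0$, independent of $\rho$, with the following property. If $E$ is an interval of length $1/\rho$ and
$$
\rho\int_E\|R-R_0\|<\kappa,\qquad\int_E\|B_\rho\|<\kappa, \tag{3.2}
$$
then the transition matrix $W$ of the homogeneous system (2.7) across $E$ satisfies $H-W^*HW\ge\gamma I$. Across such an interval, $m$ is multiplied by at most $1-\gamma$.

Divide $(0,c)$ into consecutive intervals of length $1/\rho$ and discard the remainder. For large $\rho$, the second inequality in (3.2) holds on all of them. The set
$$\Omega:=\{t\in(0,c)\mid\|R(t)-R_0\|<\kappa\}$$
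has positive measure. By Lebesgue's differentiation theorem, almost every point of $\Omega$ lies in an interval satisfying (3.2) once $\rho$ is large. By Fatou's lemma there are eventually at least $\rho|\Omega|/2$ such intervals. Since $m$ is nonincreasing, (3.1) follows.

Now apply (3.1) to $\psi=y(\lambda)-(T-\lambda)^{-1}f$. We obtain
$$
\|y(\lambda)\|_{(c,b)}\le e^{-\delta\rho}\|y(\lambda)\|+2\rho^{-N}\|f\| .
$$
If $\theta(0)<\delta$, the right-hand side tends to zero. By Lemma 2.3, all $y(\lambda)$ vanish on $(c,b)$, and so does $f$. ∎

We next remove the entries of $A$ below the diagonal by a form of Pólya's factorization [19]. Let $Y'=AY$ and $Y(0)=I$. Near $0$ the leading principal minors of $Y$ are nonzero. So $Y=LV$ with absolutely continuous factors, where $L$ is lower triangular with unit diagonal and $V$ is upper triangular. The matrix
$$V'V^{-1}=L^{-1}AL-L^{-1}L'$$
is upper triangular, and above the diagonal it agrees with $A$. Let $D$ be its diagonal part. We fix $c_0\in(0,b)$ so small that the factorization exists on $[0,c_0]$ and
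$$
N\int_0^{c_0}\|D\|\le1 . \tag{3.3}
$$
We have $Le_N=e_N$ and $e_1^*L=e_1^*$. Hence the substitution $v=S_\rho L^{-1}z_y$ turns $(\ell-\lambda)y=f$ into
$$
v'=(\rho R\Pi+D)v+\varphi\quad\text{on }[0,c_0],\qquad v_1=y, \tag{3.4}
$$
with $\varphi$ as in (2.7).

We give $\bigwedge^k\mathbb C^N$ the orthonormal basis $e_{i_1}\wedge\dots\wedge e_{i_k}$ with $i_1<\dots<i_k$. Then $|\xi\wedge\eta|\le|\xi||\eta|$ for decomposable $\xi$ and $\eta$. For a matrix $B$, let $B^{[k]}$ act on $\bigwedge^k\mathbb C^N$ by the Leibniz rule, so that $\|B^{[k]}\|\le k\|B\|$.

Let $W_k(t,s)$ be the $k$-th exterior power of the transition matrix of the homogeneous system (3.4) from $s$ to $t$. It is the transition matrix of $\xi'=(\rho R\Pi+D)^{[k]}\xi$.

The eigenvalues of $\Pi$ are the $N$-th roots of $\omega$. Denote their real parts by $\mu_1\ge\dots\ge\mu_N$, and put
$$\sigma_0:=0,\qquad\sigma_k:=\mu_1+\dots+\mu_k .$$
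Since $N$ is even, $\mu_{N+1-j}=-\mu_j$ and $\sigma_{N-k}=\sigma_k$.

We write $\alpha\lesssim\beta$ if for each $\varepsilon>0$ we have $\alpha\le C_\varepsilon e^{\varepsilon\rho}\beta$, with $C_\varepsilon$ independent of $\rho$, of $\omega$, and of the points of $[0,c_0]$ involved.

The sign pattern used in the next lemma is classical in total positivity, see [22]. The averaging in its proof is related to Kingman's convexity theorem [12].

**Lemma 3.2.** *For $1\le k\le N$ and $s,t\in[0,c_0]$,*
$$
\|W_k(t,s)\|\lesssim e^{\rho\sigma_k|\tau(t)-\tau(s)|}. \tag{3.5}
$$
*If moreover $\omega=(-1)^{k-1}$ and $s\le t$, then*
$$
\|W_k(t,s)\|\ge\tfrac16\,e^{\rho\sigma_k(\tau(t)-\tau(s))}. \tag{3.6}
$$

*Proof.* Indices are taken modulo $N$.

*Step 1: the upper bound.* For a positive diagonal matrix $G=\operatorname{diag}(d_j)$ we have
$$G^{-1}R\Pi G=\operatorname{diag}(r_jd_{j+1}/d_j)\,\Pi .$$
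This equals $g\Pi$ for the measurable choice $d_1=1$, $d_{j+1}=d_jg/r_j$, which is consistent because $g^N=r_1\cdots r_N$.

Replace this $G$ by $I$ on the set where some $d_j$ lies outside $[1/m,m]$. As $m\to\infty$, the resulting matrices $G^{-1}R\Pi G$ tend to $g\Pi$ in $L^1(0,c_0)$ by dominated convergence. Fix a large $m$, mollify $G$, and use dominated convergence again. For a given $\varepsilon>0$ we obtain a smooth positive diagonal $G$ with
$$\int_0^{c_0}\|G^{-1}R\Pi G-g\Pi\|\le\varepsilon/N .$$

The substitution $v=G\hat v$ gives $\hat v'=(\rho g\Pi+B)\hat v$ with $\int_0^{c_0}\|B\|\le\rho\varepsilon/N+C_\varepsilon$. The matrix $\Pi^{[k]}$ is normal, and the real parts of its eigenvalues lie in $[-\sigma_k,\sigma_k]$. So each nonzero solution $\xi$ of the $k$-th exterior power of the new system satisfies
$$\big|(\log|\xi|)'\big|\le\rho\sigma_kg+k\|B\| .$$
Integration gives (3.5).

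*Step 2: the lower bound without $D$.* Write $(R\Pi)^{[k]}=\sum_jr_jQ_j$ with $Q_j:=(e_je_j^*\Pi)^{[k]}$. For $j<N$, the matrix $Q_j$ replaces a factor $e_{j+1}$ by $e_j$. The matrix $Q_N$ replaces $e_1$ by $\omega e_N$, and moving $e_N$ to the last place produces the sign $(-1)^{k-1}=\omega$. Hence all $Q_j$ have nonnegative entries.

If $D$ is omitted, the transition matrix is
$$
F(r)=\sum_{m\ge0}\rho^m\sum_{j_1,\dots,j_m}Q_{j_m}\cdots Q_{j_1}\int_{s<t_1<\dots<t_m<t}r_{j_1}(t_1)\cdots r_{j_m}(t_m)\,dt_1\cdots dt_m . \tag{3.7}
$$
Let $r^{(i)}_j:=r_{j+i}$. Conjugation by the unitary matrix $\Pi^i$ turns $R\Pi$ into $\operatorname{diag}(r^{(i)}_j)\,\Pi$. Therefore $\|F(r^{(i)})\|=\|F(r)\|$. The arithmetic–geometric mean inequality gives
$$
\frac1N\sum_{i=1}^Nr_{j_1+i}(t_1)\cdots r_{j_m+i}(t_m)\ge g(t_1)\cdots g(t_m).
$$
Consequently, entry by entry,
$$
\frac1N\sum_{i=1}^NF(r^{(i)})\ge F(g,\dots,g)=\exp\big(\rho(\tau(t)-\tau(s))\Pi^{[k]}\big)\ge0 .
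$$
The operator norm is monotone on matrices with nonnegative entries. Hence $\|F(r)\|\ge e^{\rho\sigma_k(\tau(t)-\tau(s))}$.

*Step 3: the diagonal term.* The expansion of $W_k(t,s)$ in powers of $\rho$ is obtained from (3.7) by inserting the diagonal matrices $\exp\int D^{[k]}$, taken over the intervals between consecutive points of $s,t_1,\dots,t_m,t$. In each matrix entry, this multiplies every nonnegative term of the integrand by a number $e^\zeta$, and $|\zeta|\le1$ by (3.3). Since $\operatorname{Re}e^\zeta\ge e^{-1}\cos1>\frac16$, the entrywise real part of $W_k(t,s)$ is at least $\frac16F(r)$. This proves (3.6). ∎

For $1\le k\le n-1$ and $\omega=(-1)^{k-1}$, the eigenvalues of $\Pi$ are $e^{ij\pi/N}$ with $j\equiv k-1\pmod 2$. Thus
$$
\mu_k=\cos\frac{(k-1)\pi}N>\mu_{k+1}=\cos\frac{(k+1)\pi}N\ge0 . \tag{3.8}
$$

**Lemma 3.3.** *Let $1\le k\le n-1$, $\omega=(-1)^{k-1}$, and $0\le\alpha<\beta\le c_0$. If $v$ solves (3.4) and $v(\beta)=0$, then for $t\in[\alpha,\beta]$,*
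$$
|v(t)|\lesssim e^{-\rho\mu_k(\tau(t)-\tau(\alpha))}\,|v(\alpha)|+e^{\rho\mu_{k+1}(\tau(\beta)-\tau(t))}\int_\alpha^\beta|\varphi| .
$$

*Proof.* Put $p:=\tau(t)-\tau(\alpha)$, $q:=\tau(\beta)-\tau(t)$, and $\Phi:=\int_\alpha^\beta|\varphi|$.

The numbers $k$ and $N-k$ have the same parity, so (3.6) applies to $W_{N-k}(\beta,\alpha)$. By the singular value decomposition, there is an exterior product $\eta$ of $N-k$ homogeneous solutions with
$$|\eta(\alpha)|=1,\qquad|\eta(\beta)|\ge\tfrac16e^{\rho\sigma_k(p+q)} .$$
Let $\xi$ be the product of $k$ homogeneous solutions whose values at $\beta$ are orthonormal and orthogonal to the factors of $\eta(\beta)$. By Liouville's formula and (3.3),
$$
|\xi(t)\wedge\eta(t)|\ge(6e)^{-1}e^{\rho\sigma_k(p+q)} . \tag{3.9}
$$

At the point $t$ write $v=v_\xi+v_\eta$, with components in the subspaces represented by $\xi$ and $\eta$. If $v_\eta\ne0$, then $|v_\eta|\,\eta=v_\eta\wedge\eta_0$ for a decomposable $\eta_0$ with $|\eta_0|=|\eta|$. Since $\xi\wedge v_\eta=\xi\wedge v$, it follows that $|v_\eta||\xi\wedge\eta|\le|v\wedge\xi||\eta|$. The same argument applies to $v_\xi$, and therefore
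$$
|v|\,|\xi\wedge\eta|\le|v\wedge\xi|\,|\eta|+|v\wedge\eta|\,|\xi| . \tag{3.10}
$$

By (3.5), $|\xi(t)|\lesssim e^{\rho\sigma_kq}$ and $|\eta(t)|\lesssim e^{\rho\sigma_kp}$. The products $v\wedge\xi$ and $v\wedge\eta$ solve the exterior systems of degrees $k+1$ and $N-k+1$, with inhomogeneous terms $\varphi\wedge\xi$ and $\varphi\wedge\eta$. We apply variation of constants from $\beta$ to the first product and from $\alpha$ to the second. As $\sigma_{N-k+1}=\sigma_{k-1}\le\sigma_k\le\sigma_{k+1}$, estimate (3.5) yields
$$
|(v\wedge\xi)(t)|\lesssim e^{\rho\sigma_{k+1}q}\,\Phi,\qquad|(v\wedge\eta)(t)|\lesssim e^{\rho\sigma_{k-1}p}|v(\alpha)|+e^{\rho\sigma_kp}\,\Phi .
$$
Inserting these bounds and (3.9) into (3.10), we get
$$|v(t)|\lesssim e^{\rho\mu_{k+1}q}\Phi+e^{-\rho\mu_kp}|v(\alpha)|+\Phi .$$
The last term is bounded by the first, because $\mu_{k+1}\ge0$. ∎

We can now prove a theorem of Paley–Wiener type. Put
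$$\mathcal H_a:=\{f\in\mathcal H\mid f(t)=0\text{ for almost all }t\text{ with }\tau(t)>a\}.$$

**Theorem 3.4.** *There is $a_0>0$ such that, for $0\le a<a_0$, a function $f\in\mathcal H$ belongs to $\mathcal H_a$ if and only if it has an entire family of type at most $a$.*

*Proof.* Put $a_0:=\min\{\tau(c_0),\delta(0,c_0)\}$.

Let $f\in\mathcal H_a$, and let $y(\lambda)$ be the solution of $(\ell-\lambda)y=f$ that vanishes on $[\tau^{-1}(a),b)$. It lies in $\mathcal D_0$ and is entire in $\lambda$. Since $\sigma_1\le1$, variation of constants and (3.5) show that its type is at most $a$.

Conversely, let $y$ be an entire family for $f$ with $\theta(0)\le a$. By Lemma 3.1, $f$ and all $y(\lambda)$ vanish on $(c_0,b)$. Let $\beta\in[0,c_0]$ be the least number such that $f=0$ almost everywhere on $(\beta,b)$. By uniqueness for initial value problems, $z_{y(\lambda)}=0$ on $[\beta,b)$.

Suppose that $\tau(\beta)>a$, and put $d(t):=\tau(\beta)-\tau(t)$. We construct points $0=\alpha_1<\alpha_2<\dots<\alpha_n<\beta$ such that
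$$
\theta(\alpha_k)<d(\alpha_k)\cos\frac{(k-1)\pi}N . \tag{3.11}
$$
For $k=1$ this follows from $\theta(0)\le a<\tau(\beta)$.

Let (3.11) hold for some $k\le n-1$. We work on the half-axis $\lambda=(-1)^{n+k-1}\rho^N$, where $\omega=(-1)^{k-1}$. By (3.8) and (3.11), we can choose $\alpha_{k+1}\in(\alpha_k,\beta)$ so close to $\beta$ that
$$\theta(\alpha_k)<\mu_k\big(\tau(\alpha_{k+1})-\tau(\alpha_k)\big).$$
Estimate (2.2) on $[\alpha_k,\beta]$ and the equation $\ell y=\lambda y+f$ give $|v(\alpha_k)|\lesssim e^{\rho\theta(\alpha_k)}$. Also, $\int_0^\beta|\varphi|$ is bounded in $\rho$. Lemma 3.3 on $[\alpha_k,\beta]$ therefore shows that, on this half-axis,
$$
\max_{\alpha_{k+1}\le t\le\beta}|y(t,\lambda)|\lesssim e^{\rho\mu_{k+1}d(\alpha_{k+1})} .
$$
By Lemma 2.3,
$$
\theta(\alpha_{k+1})\le d(\alpha_{k+1})\,\frac{\cos((k+1)\pi/N)}{\cos(\pi/N)}<d(\alpha_{k+1})\cos\frac{k\pi}N . \tag{3.12}
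$$
The strict inequality follows from the addition formula for the cosine. This completes the induction.

For $k=n-1$, the first inequality in (3.12) gives $\theta(\alpha_n)=0$. Lemma 3.1 with $s=\alpha_n$ and any $c\in(\alpha_n,\beta)$ now shows that $f$ vanishes on $(c,b)$. This contradicts the choice of $\beta$. Hence $\tau(\beta)\le a$. ∎

The condition in Theorem 3.4 refers only to the abstract operator $T_+$. This leads to the main result.

**Theorem 3.5.** *Let two equations of order $2n\ge4$ satisfy Hypothesis 2.2. The following statements are equivalent.*

1. *Condition (2.9) holds for some $K$.*
2. *The operators $T_+$ and $\tilde T_+$ are unitarily equivalent.*
3. *There are an increasing bijection $\phi:[0,\tilde b)\to[0,b)$ and an invertible lower triangular matrix function $P$, with $\phi$, $\phi^{-1}$, and $P$ locally absolutely continuous, such that for $h:=P_{11}$,*
$$
\tilde A=\phi'\,P\,(A\circ\phi)\,P^{-1}+P'P^{-1},\qquad|h|^2\,\tilde w=\phi'\cdot(w\circ\phi), \tag{3.13}
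$$
*and the unitary operator $\mathcal Uf=h\cdot(f\circ\phi)$ satisfies $\mathcal UT_+=\tilde T_+\mathcal U$.*

*Given $K$ as in the first statement, these objects can be chosen so that $\tau\circ\phi=\tilde\tau$, $P(0)=K$, and $\tilde\Gamma\mathcal U=K\Gamma$. In particular, if $T$ and $\tilde T$ have the same spectral matrix, then the third statement holds and $\mathcal UT=\tilde T\mathcal U$.*

*Proof.* The first two statements are equivalent by Lemma 2.4, and the third implies the second. It remains to show that a unitary operator $\mathcal U$ satisfying (2.10) has the stated form.

*Step 1: supports are preserved.* Put $l:=\min\{\tau(b-),\tilde\tau(\tilde b-)\}$. Let $a_*\in[0,l]$ be maximal such that $\mathcal U\mathcal H_a=\tilde{\mathcal H}_a$ for all $0\le a<a_*$.

Suppose that $a_*<l$, and put $s:=\tau^{-1}(a_*)$ and $\tilde s:=\tilde\tau^{-1}(a_*)$. Then $\mathcal U\mathcal H_{a_*}=\tilde{\mathcal H}_{a_*}$, trivially if $a_*=0$ and by taking closures otherwise. So $\mathcal U$ intertwines the orthogonal projections onto $L^2_w(s,b)$ and $L^2_{\tilde w}(\tilde s,\tilde b)$. Its restriction to these spaces is therefore a unitary equivalence of $T_+^s$ and $\tilde T_+^{\tilde s}$.

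Such an equivalence maps entire families to entire families of the same type. Theorem 3.4 on $[s,b)$ and on $[\tilde s,\tilde b)$ now gives $\mathcal U\mathcal H_{a_*+a}=\tilde{\mathcal H}_{a_*+a}$ for all small $a\ge0$, a contradiction. Thus $a_*=l$.

One of the unions $\bigcup_{a<l}\mathcal H_a$ and $\bigcup_{a<l}\tilde{\mathcal H}_a$ is dense, so both are. Hence $\tau(b-)=\tilde\tau(\tilde b-)$.

*Step 2: the form of $\mathcal U$.* Put $\phi:=\tau^{-1}\circ\tilde\tau$ and
$$\mathcal U_0f:=\big(\phi'\cdot(w\circ\phi)/\tilde w\big)^{1/2}\,(f\circ\phi).$$
The operator $\mathcal U_0$ is unitary and maps each $\mathcal H_a$ onto $\tilde{\mathcal H}_a$. Hence $\mathcal U\mathcal U_0^{-1}$ commutes with multiplication by the indicator of every interval. It is therefore multiplication by a unimodular function. So $\mathcal Uf=h\cdot(f\circ\phi)$, where $h$ satisfies the second identity in (3.13).

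*Step 3: the coefficients.* Let $Y$ and $\tilde Y$ be the fundamental matrices for $\lambda=0$ that equal $I$ at $0$. Define
$$P:=\tilde Y\,K\,(Y\circ\phi)^{-1}.$$
Then $P$ is invertible and locally absolutely continuous, $P(0)=K$, and
$$
P'=\tilde AP-\phi'P\,(A\circ\phi). \tag{3.14}
$$
This is the first identity in (3.13).

By the patching lemma, a solution of $\ell y=0$ agrees on any $[0,c]$ with an element of $\mathcal D_0$. By (2.10), the function $h\cdot(y\circ\phi)$ thus solves $\tilde\ell\tilde y=0$ with initial vector $Kz_y(0)$. This means that the first row of $P$ is $(h,0,\dots,0)$.

Suppose that the first $j$ rows of $P$ vanish above the diagonal. For $m\ge j+2$, the entry $(j,m)$ of (3.14) reads $0=\tilde r_jP_{j+1,m}$. By induction, $P$ is lower triangular.

Finally, if the spectral matrices coincide, then the matrix $K$ given after (2.9) leaves $x$ unchanged. So $\mathcal U$ maps $\operatorname{dom}T$ onto $\operatorname{dom}\tilde T$. ∎

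**Corollary 3.6.** *Let the minimal operators of two expressions (1.1) be bounded below by $\nu$. Suppose that their recessive solutions have the same value $U(0,\lambda)X^{-1}(0,\lambda)$ on a set with an accumulation point in $(-\infty,\nu)$. Then (3.13) holds with $P(0)=I$, and the transformation $f\mapsto h\cdot(f\circ\phi)$ carries $T_F$ to $\tilde T_F$.*

*Proof.* By (2.6) and analyticity, $M=\tilde M$. Apply Theorem 3.5 with $K=I$. ∎

The usual normalizations remove the Liouville transformation.

**Corollary 3.7.** *Let two expressions (1.1) satisfy Hypothesis 2.2 and one of the following conditions.*

1. *We have $p_n=\tilde p_n$ and $w=\tilde w$ on the common part of the intervals, and (2.9) holds. The latter is the case if the spectral matrices coincide.*
2. *We have $p_0=p_1=0$, $\tilde p_0=\tilde p_1=0$, and $M=\tilde M$.*

*Then $b=\tilde b$, $w=\tilde w$, $p_j=\tilde p_j$ for all $j$, and $T=\tilde T$.*

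*Proof.* In the first case $\tau$ and $\tilde\tau$ agree on the common interval. So $\phi$ is the identity and $b=\tilde b$. The entries $(j,j+1)$ of (3.14) show that all diagonal entries of $P$ equal $h$. Since $\operatorname{tr}A=\operatorname{tr}\tilde A=0$, the determinant $\det P=h^N$ is constant. Hence $h$ is constant, $T_+=\tilde T_+$, and $T=\tilde T$.

The matrix $E:=P/h-I$ is strictly lower triangular and satisfies
$$E'=\tilde AE-EA+\tilde A-A .$$
Suppose that $E_{im}=0$ whenever $i-m<d$, where $1\le d<N$. Put $q_m:=E_{m+d,m}$ for $1\le m\le N-d$. The entries $(m+d-1,m)$ of the last equation give
$$
r_{m+d-1}\,q_m-r_{m-1}\,q_{m-1}=(A-\tilde A)_{m+d-1,m},\qquad1\le m\le N-d+1,
$$
where the terms with $q_0$ and $q_{N-d+1}$ are absent. By (2.1), the right-hand side vanishes for all but at most one index $m$. Solving from both ends towards that index, we find that all $q_m$ vanish. Induction on $d$ gives $E=0$, and so $A=\tilde A$.

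In the second case, the functions $1$ and $t$ solve both equations at $\lambda=0$, with initial vectors $e_1$ and $e_2$. Since $K=I$, Step 3 above gives $h=1$ and $h\phi=t$. Now (3.13) yields $w=\tilde w$, and $\tau=\tilde\tau$ yields $p_n=\tilde p_n$. The first case applies. ∎

For the last corollary let $b<\infty$, and let $A$ and $w$ be integrable on $(0,b)$. The boundary condition at $b$ then says that $z(b)$ lies in a fixed $n$-dimensional subspace. Let $Z(t,\lambda)$ be the $N\times n$ solution whose value at $b$ is a fixed basis of this subspace.

For $1\le j\le n+1$, let $\Delta_j(\lambda)$ be the minor of $Z(0,\lambda)$ with rows $\{1,\dots,n+1\}\setminus\{j\}$. Its zeros, counted with multiplicity, form the spectrum $\mathfrak S_j$ of the problem with the given condition at $b$ and
$$z_i(0)=0\qquad\text{for }i\le n+1,\ i\ne j .$$
In particular, $\mathfrak S_{n+1}$ is the spectrum of $T$.

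**Corollary 3.8.** *Let two regular equations satisfy Hypothesis 2.2. If $\mathfrak S_j=\tilde{\mathfrak S}_j$ for $j=1,\dots,n+1$ and $\mathfrak S_n\cap\mathfrak S_{n+1}=\emptyset$, then the equivalent statements of Theorem 3.5 hold.*

*Proof.* By Cramer's rule, $M_{nj}=\pm\Delta_j/\Delta_{n+1}$ for $j\le n$. The minors are entire of order at most $1/N$. Hadamard's theorem therefore gives $\tilde M_{nj}=c_jM_{nj}$ with constants $c_j\ne0$.

Since the two spectra are disjoint, no eigenfunction of $T$ or $\tilde T$ has $u_n(0)=0$. So all eigenvalues are simple. By (2.3) and (2.5), the mass of the spectral matrix at an eigenvalue is $\gamma\gamma^*$, where $\gamma=u(0)$ for the normalized eigenfunction. Comparing residues, we get
$$\tilde\gamma_n\overline{\tilde\gamma_j}=c_j\,\gamma_n\overline{\gamma_j}.$$
Thus $c_n>0$, and $\tilde\gamma\tilde\gamma^*=G\gamma\gamma^*G^*$ with the constant invertible matrix $G:=c_n^{-1/2}\operatorname{diag}(\bar c_j)$. Hence $\tilde M=GMG^*+H$ for a constant Hermitian $H$. This is (2.9) with $K:(x,u)\mapsto(G^{*-1}x,\ Gu+HG^{*-1}x)$. ∎

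**Remark 3.9.**

(i) Another self-adjoint condition at $0$ amounts to a change of coordinates in $\mathbb C^N$ that preserves $\mathcal J$. Theorem 3.5 therefore applies to the spectral matrices of all separated self-adjoint realizations. The conditions at $0$ may be unknown and different for the two equations.

(ii) For the banded matrices of [8] the analogue of Theorem 3.4 is immediate. The spectral transform of a finitely supported sequence is a vector polynomial, and its leading term gives the end of the support. The matrix is recovered by orthogonalization, as for block Jacobi matrices [4, Chapter VII].

(iii) Uniqueness fails in the larger class of discrete symplectic systems studied in [25]. Put
$$F(\lambda)=\begin{pmatrix}1&0\\\lambda&1\end{pmatrix},\qquad\mathcal S=\begin{pmatrix}1&-1\\0&1\end{pmatrix},$$
and consider the system $z_k=F(\lambda)\mathcal Sz_{k+1}$. Replacing its first step by the two steps $F(\lambda/2)$ and $F(\lambda/2)\mathcal S$ does not change the initial value of the recessive solution.

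Compare the direct sum of two original systems with the direct sum of the original and the modified one. Their Weyl functions coincide. However, the second exterior powers of their transition matrices over the first $k\ge2$ steps have degrees $2k$ and $2k-1$ in $\lambda$. So no renumbering of the points combined with a $\lambda$-independent transformation identifies them.

(iv) Our results concern uniqueness only. We do not characterize the matrix measures that occur as spectral matrices of (1.1), and we give no reconstruction procedure.

## References

1. V. Barcilon, On the uniqueness of inverse eigenvalue problems, *Geophys. J. R. Astr. Soc.* 38 (1974).
2. R. Beals, P. Deift, C. Tomei, *Direct and Inverse Scattering on the Line*, Amer. Math. Soc., 1988.
3. C. Bennewitz, A Paley–Wiener theorem with applications to inverse spectral theory, *Contemp. Math.* 327 (2003).
4. Yu. M. Berezanskii, *Expansions in Eigenfunctions of Selfadjoint Operators*, Amer. Math. Soc., 1968.
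5. N. P. Bondarenko, Inverse spectral problems for arbitrary-order differential operators with distribution coefficients, *Mathematics* 9 (2021).
6. G. Borg, Uniqueness theorems in the spectral theory of $y''+(\lambda-q(x))y=0$, *Proc. 11th Scandinavian Congress of Mathematicians*, Oslo, 1952.
7. L. de Branges, *Hilbert Spaces of Entire Functions*, Prentice-Hall, 1968.
8. O. Došlý, P. Hasil, Friedrichs extension of operators defined by symmetric banded matrices, *Linear Algebra Appl.* 430 (2009).
9. J. Eckhardt, F. Gesztesy, R. Nichols, G. Teschl, Inverse spectral theory for Sturm–Liouville operators with distributional potentials, *J. London Math. Soc.* 88 (2013).
10. A.-W. Guan, C.-F. Yang, N. P. Bondarenko, Solving Barcilon's inverse problems by the method of spectral mappings, *J. Differential Equations* (2025).
11. I. G. Khachatryan, Reconstruction of a differential equation from the spectrum, *Funct. Anal. Appl.* 10 (1976).
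12. J. F. C. Kingman, A convexity property of positive matrices, *Quart. J. Math.* 12 (1961).
13. H. Langer, B. Textorius, On generalized resolvents and $Q$-functions of symmetric linear relations (subspaces) in Hilbert space, *Pacific J. Math.* 72 (1977).
14. Z. L. Leibenzon, The inverse problem of spectral analysis for higher-order ordinary differential operators, *Trudy Moskov. Mat. Obshch.* 15 (1966).
15. V. A. Marchenko, Some questions of the theory of one-dimensional linear differential operators of the second order I, *Trudy Moskov. Mat. Obshch.* 1 (1952).
16. M. Marletta, A. Zettl, The Friedrichs extension of singular differential operators, *J. Differential Equations* 160 (2000).
17. V. I. Matsaev, On the existence of a transformation operator for differential equations of higher order, *Dokl. Akad. Nauk SSSR* 130 (1960).
18. M. Möller, A. Zettl, Symmetric differential operators and their Friedrichs extension, *J. Differential Equations* 115 (1995).
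19. G. Pólya, On the mean-value theorem corresponding to a given linear homogeneous differential equation, *Trans. Amer. Math. Soc.* 24 (1922).
20. W. T. Reid, *Ordinary Differential Equations*, Wiley, 1971.
21. L. A. Sakhnovich, The inverse problem for differential operators of order $n>2$ with analytic coefficients, *Mat. Sb.* 46 (1958).
22. B. Schwarz, Totally positive differential systems, *Pacific J. Math.* 32 (1970).
23. A. Wang, A. Zettl, Characterization of domains of symmetric and self-adjoint ordinary differential operators, *Electron. J. Differential Equations* 2018, No. 15.
24. V. A. Yurko, *Method of Spectral Mappings in the Inverse Problem Theory*, VSP, 2002.
25. P. Zemánek, The Friedrichs extension of a class of discrete symplectic systems, *J. Spectr. Theory* (2025).
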